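\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
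\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nonradial dynamics above the first excited energy]{Global dynamics above the first excited energy for the cubic NLS with a potential, without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the small-mass $H^1(\R^3)$ solutions of the focusing cubic Schr\"odinger equation with a potential, up to energies slightly above that of the unstable solitons. We assume no symmetry of the data or the potential, and no finite variance. The potential may have any finite number of bound states. In each time direction a solution blows up in finite time, relaxes to the size of the small bound states, or is trapped by the unstable solitons. The trapped data form a $C^1$ hypersurface which locally separates the other two behaviors, and all nine combinations occur. With one bound state, relaxation means scattering to the ground states. This extends Nakanishi's radial classification. For the zero potential it removes the radial assumption from the Nakanishi--Schlag trichotomy. The main step is a one-pass theorem without symmetry.
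\end{abstract}
\maketitle

\section{Introduction}

We study
\begin{equation}\label{nls}
 i\p_tu=Hu-|u|^2u,\qquad H=-\Delta+V,\qquad u(0)=u_0\in H^1(\R^3).
\end{equation}
This is the complex conjugate of the equation in \cite{N2}. We write $T_+$ for the maximal forward existence time. The conserved mass and energy are
\[
 M(u)=\|u\|_2^2,\qquad E_V(u)=\tfrac12\|\na u\|_2^2+\tfrac12\int V|u|^2-\tfrac14\|u\|_4^4 .
\]
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, and put $m=M(Q)$. Then $\|\na Q\|_2^2=3m$, $\|Q\|_4^4=4m$ and $E_0(Q)=m/2$.

At small mass there are two kinds of solitons. Small ones bifurcate from the eigenfunctions of $H$; those from the lowest eigenvalue are the ground states $\Phi[z]$. Large, unstable ones are close to concentrated copies of $Q$ and have $ME_V\approx M(Q)E_0(Q)$. If $H$ has one eigenvalue, the first excited states are of the second kind.

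\subsection{Previous results}
For $V=0$ and radial data with $ME_0$ at most slightly above $M(Q)E_0(Q)$, Nakanishi and Schlag \cite{NS} classified the dynamics into nine sets. Nakanishi treated radial potentials with a single eigenvalue and radial data of small mass, first below the first excited energy \cite{N1} and then slightly above it \cite{N2}. The main theorem of \cite{N2} says that, in each time direction, a solution scatters to the ground states, blows up, or is trapped by the first excited states. It also says that the trapped data form a $C^1$ hypersurface and that all nine combinations occur.

Without symmetry, the best result with a trapping potential is due to Masaki, Murphy and Segata \cite{MMS}. It assumes one eigenvalue and energy strictly \emph{below} the first excited energy. It gives either scattering to the ground states or unbounded growth of the $H^1$ norm, possibly in infinite time.

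For $V=0$ without symmetry, scattering below the threshold $M(Q)E_0(Q)$ is due to \cite{DHR}, and the threshold itself is studied in \cite{DR,GI}. Finite-time blow-up below the threshold was recently proved by Yang \cite{Y}; see also Liu and Yang \cite{LY}. Above the threshold there are local center-stable manifolds \cite{Sc,Be} and sufficient conditions for scattering or blow-up of finite-variance data \cite{DR2}. To our knowledge, no classification of nonradial solutions above the threshold was known, even for $V=0$.

\subsection{New results}
Let $P_d$ be the orthogonal projection onto the span of the eigenfunctions of $H$ with negative eigenvalues, and let $P_c=1-P_d$. We assume throughout that
\begin{equation}\label{V}
 V\in W^{1,3/2}(\R^3;\R),\qquad \|e^{-itH}P_c\|_{L^1\to L^\infty}\le C|t|^{-3/2}.
\end{equation}
The first condition gives $V\in L^{3/2}\cap L^3$, so $H$ has domain $H^2$ and $P_d$ has finite rank. The second holds if in addition $V\in L^p$ for some $p<3/2$ and zero is neither an eigenvalue nor a resonance \cite{Go,BG}. Thus every real Schwartz potential with no zero eigenvalue or resonance is allowed, including $V=0$.

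Let $G$ be the group of maps $(g\fy)(x)=e^{i\theta}\fy(x-a)$. Put $|g|=\dist(\theta,2\pi\mathbb Z)+|a|$ and $\cQ=\{gQ:g\in G\}$. For $0\ne\fy\in H^1$ put $\la(\fy)=M(\fy)/m$, and let $\fy^\sharp(x)=\la\fy(\la x)$ with $\la=\la(\fy)$. Then $M(\fy^\sharp)=m$. Define
\begin{gather*}
 d(\fy)=\dist_{H^1}(\fy^\sharp,\cQ),\qquad
 D(\fy)=\|\na\fy^\sharp\|_2^2-3m=\frac{M(\fy)\|\na\fy\|_2^2}{m}-3m,\\
 \ga(\fy)^2=\frac1m\max\bigl\{M(\fy),\ M(\fy)E_V(\fy)-M(Q)E_0(Q)\bigr\}.
\end{gather*}
We work in the open invariant set
\[
 \cH_\e=\{\fy\in H^1(\R^3)\setminus\{0\}:\ \ga(\fy)<\e\}.
\]
The regions treated in \cite{N1,N2,MMS} lie in $\cH_\e\cup\{0\}$ once their smallness parameters are small enough, because mass times the first excited energy tends to $M(Q)E_0(Q)$ as the mass tends to $0$.

We say that $u$ \emph{relaxes} if $T_+=\infty$ and $\limsup_{t\to\infty}\|u(t)\|_4<1$. Given $\de>0$, put
\begin{align*}
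 \cS&=\{u_0\in\cH_\e: u\text{ relaxes}\},\qquad
 \cB=\{u_0\in\cH_\e: T_+<\infty\},\\
 \cT&=\{u_0\in\cH_\e: T_+=\infty,\ \limsup_{t\to\infty}d(u(t))<\de\}.
\end{align*}
The complex conjugate sets $\overline\cS,\overline\cB,\overline\cT$ describe the same behaviors in negative time.

\begin{thm}\label{main}
Assume \eqref{V}. There are $\de,\e_0,C>0$, depending only on $V$, such that the following hold for $0<\e\le\e_0$.
\begin{enumerate}
\item[(a)] $\cH_\e$ is the disjoint union of $\cS$, $\cB$ and $\cT$.
\item[(b)] If $u_0\in\cS$, then
\[
 \limsup_{t\to\infty}\|u(t)\|_4\le CM(u_0)^{1/2},\qquad \limsup_{t\to\infty}\|P_cu(t)\|_4\le CM(u_0)^{5/4}.
\]
If $P_d$ has rank at most one, then $u$ scatters to the ground states: for some $u_+\in H^1$ and some $C^1$ function $z$,
\begin{equation}\label{scat}
 \|u(t)-\Phi[z(t)]-e^{it\Delta}u_+\|_{H^1}\to0\qquad(t\to\infty).
\end{equation}
Here $\Phi=0$ if $P_d=0$.
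\item[(c)] If $u_0\in\cT$, then $\limsup_{t\to\infty}d(u(t))\le C\ga(u_0)$. If $u_0\in\cT\cap\overline\cT$, then $d(u(t))\le C\ga(u_0)$ for all $t\in\R$.
\item[(d)] $\cS$ is open, and $\cT$ is a $C^1$ submanifold of $H^1(\R^3)$ of codimension one. Each point of $\cT$ has a neighborhood which $\cT$ divides into two connected open sets, one in $\cS$ and one in $\cB$. The manifolds $\cT$ and $\overline\cT$ meet transversally, in a $C^1$ submanifold of codimension two.
\item[(e)] Each of the nine sets $\mathcal X\cap\overline{\mathcal Y}$, with $\mathcal X,\mathcal Y\in\{\cS,\cB,\cT\}$, contains infinitely many orbits.
\end{enumerate}
\end{thm}

Compared with \cite{N2}, this removes the radial symmetry of both the data and the potential, and the restriction to one eigenvalue. Compared with \cite{MMS}, it goes above the excited energy. It also excludes growth in infinite time, since by (a) every forward global solution in $\cH_\e$ is bounded in $H^1$. The main step is the following one-pass theorem.

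\begin{thm}\label{onepass}
Assume \eqref{V}. For every sufficiently small $\si>0$ there is $\de(\si)>0$ with the following property. Suppose $\ga(u_0)\le\de(\si)$ and $d(u_0)\le\de(\si)$, and let $0<t_1<T_+$.
\begin{enumerate}
\item[(i)] If $D(u(t_1))\ge\si$, then $T_+<\infty$, and $D(u(t))>0$ on $[t_1,T_+)$.
\item[(ii)] If $D(u(t_1))\le-\si$, then $u$ relaxes.
\end{enumerate}
\end{thm}

For $V=0$, scaling makes the mass arbitrarily small without changing $d$ or $ME_0$. Hence Theorem \ref{main} gives the following.

\begin{cor}
Let $V=0$ and $0<\e\le\e_0$. Every nonzero $H^1(\R^3)$ solution with $M(u)E_0(u)<M(Q)E_0(Q)+m\e^2$ does exactly one of the following in each time direction: it scatters, it blows up in finite time, or it is global with $\limsup d(u(t))\le C\e$. Parts {\rm(d)} and {\rm(e)} hold in this region.
\end{cor}

We note three limits of these results. With several eigenvalues we do not determine which small bound state is selected; for small data this is studied under Fermi golden rule hypotheses in \cite{CM}. The condition $V\in W^{1,3/2}$, also assumed in \cite{MMS}, excludes some radial potentials allowed in \cite{N2}. Finally, we do not address the global connectedness of $\cT$ and $\cT\cap\overline\cT$, which \cite{N2} proves in the radial case.

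\subsection{Method}
The one-pass strategy is from \cite{NS}. On the blow-up side, \cite{NS,N2} use the radial Sobolev inequality. We use Yang's mass-adapted virial functional \cite{Y} instead. Its error bound in \cite{Y} is a small multiple of $\|\na u\|_2^2$. That bound does not suffice near $\cQ$, where the main term vanishes. We localize one factor of the error away from the soliton. The error then becomes a small multiple of $D(u)$, while the functional is still small near $\cQ$ (Lemma \ref{vir2}).

On the other side we do not use a profile decomposition around the ground states. We combine an $L^4$ decay criterion, which is insensitive to the number of bound states, with an interaction Morawetz estimate. The manifold is constructed by invariant cones. We do not modulate the difference of two solutions, which avoids the derivative loss caused by translations.

\section{Dynamics near the solitons}

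We write $\|\cdot\|$ for the $H^1$ norm and $\ip fg=\re\int f\bar g$. Implicit constants depend only on $V$ unless indicated.

\subsection{Rescaling and local theory}
For $\la>0$, the function $U(t,x)=\la u(\la^2t,\la x)$ solves
\begin{equation}\label{nlsl}
 i\p_tU=H_\la U-|U|^2U,\qquad H_\la=-\Delta+V_\la,\quad V_\la(x)=\la^2V(\la x).
\end{equation}
We put $V_0=0$. This rescaling does not change $d$ or $D$. We call $U$ \emph{normalized} if $\la=\la(u_0)$. In that case, with $\ga=\ga(u_0)$,
\begin{equation}\label{norm}
 M(U)=m,\qquad E_{V_\la}(U)\le m/2+\ga^2,\qquad \la\le\ga^2.
\end{equation}
We always assume $\la,\ga\le1$. When working with \eqref{nlsl}, $P_c$ and $P_d$ refer to $H_\la$. The dispersive estimate in \eqref{V} holds for $H_\la$ with the same constant, and
\begin{equation}\label{small}
 \|\na V_\la\|_{3/2}+\|V_\la\|_3\lesssim\la,\qquad \|V_\la\|_2\lesssim\la^{1/2},\qquad \|P_d\|_{L^2\to L^4}\lesssim\la^{3/4}.
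\end{equation}

For a potential $W\in\dot W^{1,3/2}\subset L^3$ we have $\|Wf\|_{W^{1,6/5}}\lesssim\|\na W\|_{3/2}\|f\|$. So the usual Strichartz contraction argument \cite{Ca,KT} gives local well-posedness in $C_tH^1\cap L^2_tW^{1,6}$. On compact time intervals the solution depends smoothly on the data and on $W\in\dot W^{1,3/2}$. If $T_+<\infty$, then $\|\na U(t)\|_2\to\infty$ as $t\to T_+$.

If $\|U(t)\|\le B$ on an interval, then $\|\p_tU\|_{H^{-1}}\lesssim_B1$. By interpolation and energy conservation,
\begin{equation}\label{holder}
 \|U(t)\|_4\text{ and }\|\na U(t)\|_2^2\text{ have a modulus of continuity depending only on }B.
\end{equation}
With $J=2\im(\bar U\na U)$, we have in the sense of distributions
\begin{equation}\label{cons}
\begin{split}
 \p_t|U|^2&=-\dv J,\\
 \p_tJ_k&=-4\sum_l\p_l\re(\p_k\bar U\p_lU)+\p_k(\Delta|U|^2+|U|^4)-2|U|^2\p_kV_\la .
\end{split}
\end{equation}

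\subsection{Known facts about $Q$}
Let $Lv=(1-\Delta-3Q^2)\re v+i(1-\Delta-Q^2)\im v$ and $\cA=-iL$. We use the following results.
\begin{enumerate}
\item[(F1)] \cite{W1,Li,Kw} We have $\|v\|_4^4\le\frac4{3\sqrt3\,m}\|v\|_2\|\na v\|_2^3$. If $M(\fy_n)=m$, $\|\na\fy_n\|_2^2\to3m$ and $\|\fy_n\|_4^4\to4m$, then $\dist_{H^1}(\fy_n,\cQ)\to0$.
\item[(F2)] \cite{W2,Kw,DR} The form $\ip{Lv}v$ has exactly one negative direction and is nonnegative on imaginary functions. The kernel of $L$ is $\cN=\operatorname{span}_\R\{iQ,\p_1Q,\p_2Q,\p_3Q\}$. There are $\al>0$ and nonzero Schwartz functions $Y_+$ and $Y_-=\overline{Y_+}$ with $\cA Y_\pm=\pm\al Y_\pm$.
\item[(F3)] \cite[Theorems 2 and 3]{DR} Let $V=0$. An $H^1(\R^3)$ solution with $M=m$, $E_0=m/2$ and $\|\na u_0\|_2^2<3m$ is global, and scatters in $H^1$ in at least one time direction.
\end{enumerate}

If $\ip{L\xi}\xi<0$, there are $c_\xi,C_\xi>0$ such that
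\begin{equation}\label{coer}
 c_\xi\dist_{H^1}(v,\cN)^2\le\ip{Lv}v+C_\xi\ip{L\xi}v^2 .
\end{equation}
Indeed, by (F2) the form is nonnegative on $\{\ip{L\xi}\cdot=0\}$, and its null vectors there lie in $\cN$. It is coercive there modulo $\cN$, because $L$ is a compact perturbation of $1-\Delta$. Splitting off a multiple of $\xi$ gives \eqref{coer}.

Since $LY_\pm=\pm i\al Y_\pm$, we have $\ip{LY_\pm}{Y_\pm}=0$. Since $L(iQ)=0$, we also have $\ip Q{Y_\pm}=0$. The function $Y_+-Y_-$ is imaginary and not in $\cN$, so $\ip{LY_+}{Y_-}<0$. We normalize $\ip{LY_+}{Y_-}=-1$. Then $Y_++Y_-$ is a negative direction of $L$. So is $Q$, because $LQ=-2Q^3$. Two negative directions cannot be $L$-orthogonal, so we may choose the sign of $Y_+$ such that
\begin{equation}\label{sign}
 \ip{Q^3}{Y_+}>0 .
\end{equation}

Put $b_\pm(v)=-\ip{LY_\mp}v$. These functionals vanish on $\cN$. The group $e^{t\cA}$ preserves $\ip{L\cdot}\cdot$, and so
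\[
 b_\pm(Y_\pm)=1,\quad b_\pm(Y_\mp)=0,\quad b_+(\bar v)=b_-(v),\quad b_\pm(e^{t\cA}v)=e^{\pm\al t}b_\pm(v).
\]

Let $S_t$ be the flow of \eqref{nlsl}, with $V_\la$ replaced by any of its translates. Taylor expansion at the data $Q$ and the potential $0$ gives, for $|t|\le1$ and small $v,v',\la$,
\begin{align}
 S_t(Q+v)&=e^{it}(Q+e^{t\cA}v)+O(\|v\|^2+\la),\label{tay1}\\
 S_t(Q+v')-S_t(Q+v)&=e^{it}e^{t\cA}(v'-v)+O\bigl((\|v\|+\|v'\|+\la)\|v'-v\|\bigr),\label{tay2}
\end{align}
with errors in $H^1$. Suppose that $U(n)=g_n(Q+v_n)$ and $U(n+1)=g_{n+1}(Q+v_{n+1})$, with $v_n,v_{n+1}$ small. Then \eqref{tay1} bounds $\|h_nQ-Q\|$, where $h_n:=e^{i}g_{n+1}^{-1}g_n$, and hence
\begin{equation}\label{hn}
 |h_n|\lesssim\|v_n\|+\|v_{n+1}\|+\la .
\end{equation}

\subsection{Two estimates}

\begin{lem}\label{var}
Let $\fy\in H^1$ satisfy \eqref{norm}, and write $d=d(\fy)$, $D=D(\fy)$. Then
\begin{gather}
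 4\|\na\fy\|_2^2-3\|\fy\|_4^4\le-2D+C\ga^2(1+\|\na\fy\|_2),\label{K}\\
 |D|\lesssim d+d^2,\qquad d\lesssim|D|+\ga.\label{dD}
\end{gather}
If $d$ is small and $\fy=g(Q+v)$ with $\|v\|=d$, then
\begin{equation}\label{db}
 d\lesssim|b_+(v)|+|b_-(v)|+\ga .
\end{equation}
\end{lem}

\begin{proof}
We have $\int|V_\la||\fy|^2\le\|V_\la\|_3\|\fy\|_3^2\lesssim\la\|\na\fy\|_2$. Therefore
\begin{equation}\label{E0}
 E_0(\fy)\le m/2+C\ga^2(1+\|\na\fy\|_2).
\end{equation}
The left side of \eqref{K} equals $12E_0(\fy)-2\|\na\fy\|_2^2$, so \eqref{K} follows. The first bound in \eqref{dD} is clear. So is the second when $|D|+\ga\gtrsim1$.

If $|D|+\ga$ is small, then $d$ is small by \eqref{E0} and (F1). When $d$ is small the distance to $\cQ$ is attained, and the corresponding $v$ is $H^1$-orthogonal to $\cN$. Expanding $E_0+M/2$ at its critical point $Q$ gives $\ip{Lv}v\le C(\ga^2+d^3)$. Also $D=\|\fy\|^2-\|Q\|^2=-\ip{LQ}v+d^2$. Now \eqref{coer} with $\xi=Q$ gives \eqref{dD}, and with $\xi=Y_++Y_-$ it gives \eqref{db}.
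\end{proof}

\begin{lem}\label{hyp}
There is $\de_0>0$ such that the following holds. If $U$ is normalized, $\ga\le\de_0$, and $d(U(t))\le\de_0$ on $[t_1,t_2]$, then on this interval
\[
 d(U(t))\lesssim e^{-\al(t-t_1)/2}d(U(t_1))+e^{-\al(t_2-t)/2}d(U(t_2))+\ga .
\]
\end{lem}

\begin{proof}
By \eqref{tay1},
\begin{equation}\label{unit}
 d(U(t+s))\lesssim d(U(t))+\la\qquad\text{if }|s|\le1,\ d(U(t))\le\de_0 .
\end{equation}
So we may assume that $t_1=0$ and that $t$ and $t_2=K$ are integers. Write $U(n)=g_n(Q+v_n)$ with $\|v_n\|=d_n:=d(U(n))$. By \eqref{tay1}, \eqref{hn} and \eqref{unit},
\[
 Q+v_{n+1}=h_n(Q+e^{\cA}v_n)+O(d_n^2+\la),\qquad |h_n|\lesssim d_n+\la .
\]
The functionals $b_\pm$ vanish on $\cN$ and have Schwartz kernels. Hence $b_\pm(hQ-Q)=O(|h|^2)$ and $b_\pm(hw-w)=O(|h|\|w\|)$, which gives
\[
 b_\pm(v_{n+1})=e^{\pm\al}b_\pm(v_n)+O(d_n^2+\la).
\]
Iterate this forward from $0$ for $b_-$ and backward from $K$ for $b_+$, and use \eqref{db}. With $\omega_n=e^{-\al n/2}d_0+e^{-\al(K-n)/2}d_K+\ga$ we get
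\[
 d_n\lesssim\omega_n+\de_0\sum_{k=0}^Ke^{-\al|n-k|}d_k .
\]
Since $\omega_k\le e^{\al|n-k|/2}\omega_n$, the number $R=\max_nd_n/\omega_n$ satisfies $R\lesssim1+\de_0R$. So $R\lesssim1$ if $\de_0$ is small.
\end{proof}

\section{Relaxation}

In this section $y(t)=\|U(t)\|_4$. The first lemma uses the classical splitting of the Duhamel integral into the recent and the distant past \cite{LS,Ta}.

\begin{lem}\label{crit}
There are $\nu>0$ and numbers $\tau(B)$, $B>0$, such that the following holds for all small $\la$ and all solutions of \eqref{nlsl} with $M(U)\le2m$.
\begin{enumerate}
\item[(i)] Suppose that, for some $t_0\ge0$, we have $y<B$ on $[0,t_0]$, $y<\nu$ on $[(t_0-\tau(B))_+,t_0]$, and
\[
 \sup_{t\ge t_0}\|e^{-itH_\la}P_cU(0)\|_4<\nu/8 .
\]
Then $U$ is forward global and $y<\nu$ on $[t_0,\infty)$.
\item[(ii)] If $U$ is forward global and $\limsup_{t\to\infty}y(t)\le\nu$, then
\[
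 \limsup_{t\to\infty}y(t)\lesssim\la^{3/4},\qquad\limsup_{t\to\infty}\|P_cU(t)\|_4\lesssim\la^{3/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\ell(t)=\|e^{-itH_\la}P_cU(0)\|_4$. The operator $e^{-itH_\la}P_c$ is bounded on $H^1$ uniformly in $t$. It maps $L^{4/3}$ to $L^4$ with norm $O(|t|^{-3/4})$. By density, $\ell(t)\to0$ as $t\to\infty$.

Let $\tau>0$, and split the Duhamel integral for $P_cU(t)$ at $(t-\tau)_+$. If $t>\tau$, the earlier part equals $e^{-i\tau H_\la}P_cU(t-\tau)-e^{-itH_\la}P_cU(0)$, so it is $O(1)$ in $L^2$. We bound it in $L^\infty$ by \eqref{V} and $\|U\|_3^3\le\|U\|_2y^2$, and then interpolate. This gives
\begin{equation}\label{L4}
 \|P_cU(t)\|_4\le\ell(t)+C\Bigl(\int_0^{(t-\tau)_+}\frac{y(s)^2\,ds}{(t-s)^{3/2}}\Bigr)^{1/2}+C\int_{(t-\tau)_+}^t\frac{y(s)^3\,ds}{(t-s)^{3/4}} .
\end{equation}
Moreover $y\le\|P_cU\|_4+C\la^{3/4}$ by \eqref{small}.

For (i), take $\tau=\nu^{-4}$ and $\tau(B)\ge\tau$. At a first time $t>t_0$ with $y(t)=\nu$ we would have
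\[
 \nu\le C\la^{3/4}+\nu/8+CB\tau(B)^{-1/4}+C\nu^2 .
\]
This is false if we first take $\nu$ small, and then $\la$ small and $\tau(B)$ large. The bound on $y$ and energy conservation give an $H^1$ bound, so $U$ is global.

For (ii), let $\bar y=\limsup y$. By \eqref{L4}, $\limsup\|P_cU\|_4\lesssim\tau^{-1/4}\bar y+\tau^{1/4}\bar y^3$ for every $\tau>0$. Hence $\limsup\|P_cU\|_4\lesssim\bar y^2$. So $\bar y\lesssim\la^{3/4}+\nu\bar y$, and both bounds follow for small $\nu$.
\end{proof}

We have $\|u(\la^2t)\|_4=\la^{-1/4}y(t)$. So for small $\la$, $u$ relaxes if and only if $U$ is forward global with $\limsup y\le\nu$. In that case Lemma \ref{crit}(ii) gives the two bounds in Theorem \ref{main}(b). A relaxing solution also satisfies the hypotheses of Lemma \ref{crit}(i) for some $B$ and $t_0$. For fixed $\la$ these are open conditions on $U(0)$. Therefore $\cS$ is open.

\begin{lem}\label{lin}
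For $\fy\in H^1$ and $t\ge0$, we have $\|e^{-itH_\la}P_c\fy\|_4\le\|e^{it\Delta}\fy\|_4+C\la^{1/2}\|\fy\|$.
\end{lem}

\begin{proof}
By Duhamel's formula,
\[
 \|P_ce^{it\Delta}\fy-e^{-itH_\la}P_c\fy\|_4\lesssim\|V_\la\|_2\int_0^t(t-s)^{-3/4}\|e^{is\Delta}\fy\|_4\,ds .
\]
The function $\|e^{is\Delta}\fy\|_4$ has norm $O(\|\fy\|)$ in $L^\infty_s\cap L^{8/3}_s$, and $|s|^{-3/4}\in L^1+L^{8/5}$. Now use \eqref{small} for $V_\la$ and for $P_d$.
\end{proof}

The next proof follows the interaction Morawetz argument of Dodson and Murphy \cite{DM}.

\begin{lem}\label{mor}
For each $\si\in(0,1)$ the following holds if $\la$ is small enough, depending on $\si$. If $U$ is normalized and $D(U(t))\le-\si$ on its whole forward lifespan, then $u$ relaxes.
\end{lem}

\begin{proof}
The solution is forward global with $\|U(t)\|^2\le4m$. So $y<B$ for an absolute constant $B$.

Let $0<\theta\le\si/2$. Choose a radial $\chi\in C_c^\infty(\{|x|<1\})$ with $0\le\chi\le1$, $\chi=1$ on $\{|x|\le1/2\}$, and $\int(\chi^2-\chi^4)\le\theta$. Let $d\pi=dR/(R\log N)$, a probability measure on $[N,N^2]$, and put
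\[
 \psi(x)=\int(\chi^2*\chi^2)(x/R)\,d\pi,\qquad \psi_1(x)=\int(\chi^4*\chi^2)(x/R)\,d\pi,\qquad X(x)=\psi(x)x .
\]
Then $|\psi-\psi_1|\le\theta$, $|x||\na\psi|\lesssim_\chi1/\log N$ and $|\na^3X|\lesssim_\chi N^{-2}$. The quantity
\[
 I(t)=\iint|U(\tilde x)|^2X(x-\tilde x)\cdot J(x)\,dx\,d\tilde x
\]
is bounded in $t$. Take $N$ large, and then $\la$ so small that $\la\|X\|_\infty\le\theta$. By \eqref{cons} and \eqref{small},
\begin{align*}
 I'(t)={}&\iint\psi(x-\tilde x)\bigl[4|U(\tilde x)|^2|\na U(x)|^2-J(\tilde x)\cdot J(x)\bigr]\\
 &-3\iint\psi_1(x-\tilde x)|U(\tilde x)|^2|U(x)|^4+O(\theta).
\end{align*}

Put $\chi_{R,a}=\chi((\cdot-a)/R)$ and $v=\chi_{R,a}U$. Then $\int\chi_{R,a}^2J=2\im\int\bar v\na v$. Integrating by parts, $\|\na v\|_2^2$ differs from $\int\chi_{R,a}^2|\na U|^2$ by $O_\chi(N^{-2})$, which is at most $\theta$ for large $N$. Choose $\xi\in\R^3$ so that $\tilde v=e^{-i\xi\cdot x}v$ has zero momentum. Then
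\[
 M(v)\|\na\tilde v\|_2^2=M(v)\|\na v\|_2^2-\Bigl|\im\int\bar v\na v\Bigr|^2 .
\]
Writing out the convolutions, we obtain
\[
 I'(t)=\iint M(v)\bigl(4\|\na\tilde v\|_2^2-3\|v\|_4^4\bigr)\,\frac{da}{R^3}\,d\pi+O(\theta).
\]
We have $M(v)\le m$ and $\|\na\tilde v\|_2^2\le3m-\si/2$. So (F1) gives $4\|\na\tilde v\|_2^2-3\|v\|_4^4\gtrsim\si\|v\|_4^4$.

Summing the Gagliardo--Nirenberg inequality over unit cubes $\square$ gives $y^4\lesssim\|U\|^3\sup_\square\|U\|_{L^2(\square)}$. So if $y(t)\ge\nu/2$, some unit cube carries mass $\gtrsim1$. For every $a$ within distance $R/4$ of that cube, $M(v)\|v\|_4^4\gtrsim1$. Hence
\[
 I'(t)\ge c\si\mathbf 1_{\{y(t)\ge\nu/2\}}-C\theta ,
\]
with $c,C$ independent of $\theta$. Since $I$ is bounded, the set $\{y\ge\nu/2\}$ has upper density $O(\theta/\si)$ in $[0,\infty)$.

By \eqref{holder}, each time with $y\ge\nu$ is followed by an interval of fixed length on which $y\ge\nu/2$. If $\theta$ is small enough in terms of $\si$ and $\tau(B)$, there are therefore arbitrarily late closed intervals of length $\tau(B)$ on which $y<\nu$. Lemma \ref{crit} now applies.
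\end{proof}

\begin{lem}\label{sc}
Suppose that $P_d$ has rank at most one, $M(u)$ is small and $u$ relaxes. Then \eqref{scat} holds.
\end{lem}

\begin{proof}
We use the original variables. Let $\phi_0$ be the real normalized eigenfunction; if there is none, put $\phi_0=\Phi=0$. By \cite[Lemma 2.1]{GNT}, for small $z\in\mathbb C$ there is a $C^1$ map $z\mapsto\Phi[z]\in H^2\cap W^{1,1}$ such that
\[
 H\Phi-|\Phi|^2\Phi=\omega[z]\Phi,\quad\omega[z]\in\R,\quad \int\Phi[z]\phi_0=z,\quad\Phi[e^{i\theta}z]=e^{i\theta}\Phi[z].
\]
Put $z(t)=\int u(t)\phi_0$ and $\xi=u-\Phi[z]$, so that $\xi=P_c\xi$. Let $F=|u|^2u-|\Phi|^2\Phi$. Then
\[
 i\p_t\xi=H\xi+\Gamma,\qquad \Gamma=-F-i\Phi'[z](\dot z+i\omega z),
\]
where $\Phi'$ is the real derivative. Pairing with $\phi_0$ gives $|\dot z+i\omega z|=|\int F\phi_0|$.

For large $t$, Lemma \ref{crit}(ii) gives $\|u\|_3+\|\Phi\|_{W^{1,3}}\lesssim M(u)^{1/2}$. We have the pointwise bounds
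\[
 |F|\lesssim(|u|+|\Phi|)^2|\xi|,\qquad |\na F|\lesssim|u|^2|\na\xi|+(|u|+|\Phi|)|\na\Phi||\xi| .
\]
Hence $\|\Gamma\|_{W^{1,6/5}}\lesssim M(u)\|\xi\|_{W^{1,6}}$ for $t\ge T$, say.

By \eqref{V} and \cite{KT}, $e^{-itH}P_c$ satisfies the endpoint Strichartz estimates. Apply them first to $\xi$, and then to $P_c\p_k\xi$, using
\[
 (i\p_t-H)\p_k\xi=(\p_kV)\xi+\p_k\Gamma,\qquad \|(\p_kV)\xi\|_{6/5}+\|P_d\p_k\xi\|_6\lesssim\|\xi\|_6 .
\]
On any interval $[T,T']$ we get
\[
 \|\xi\|_{L^2W^{1,6}}\lesssim\|\xi(T)\|+M(u)\|\xi\|_{L^2W^{1,6}} .
\]
So $\xi\in L^2([T,\infty);W^{1,6})$. Then $(i\p_t+\Delta)\xi=V\xi+\Gamma\in L^2([T,\infty);W^{1,6/5})$, and $e^{-it\Delta}\xi(t)$ converges in $H^1$.
\end{proof}

\section{A virial inequality near the solitons}

Let $\fy\in H^1$ with $M(\fy)=m$. Fix $k\in\{1,2,3\}$, and write $x=(s,x')$ with $s=x_k$. Put
\[
 \rho(s)=\int|\fy|^2dx',\qquad j(s)=2\int\im(\bar\fy\,\p_k\fy)\,dx',\qquad\beta(s)=\|\p_k\fy(s,\cdot)\|_{L^2(\R^2)} .
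\]
Then $|(\sqrt\rho)'|\le\beta$ and $|j|\le2\sqrt\rho\,\beta$. The functions $\rho\in H^1(\R)\cap L^1$ and $j\in L^1\cap L^2$ depend continuously on $\fy\in H^1$. Define
\begin{equation}\label{max}
 \rho^*(s)=\sup_{r\in\R}\,2\int_0^1(1-\tau)\rho(s+\tau r)\,d\tau=\sup_{s_1\ne s}\frac2{(s_1-s)^2}\int_s^{s_1}(s_1-z)\rho(z)\,dz .
\end{equation}
We have $\rho^*\ge\rho$, and $\rho^*(s)\to0$ as $|s|\to\infty$. Using a subscript for the direction, put
\[
 \Omega_\eta(\fy)=\bigcup_{k=1}^3\{x\in\R^3:\rho_k^*(x_k)\le\eta\}.
\]

The functional in the next lemma and its construction are due to Yang \cite{Y}; an $H^1$ version is in \cite{LY}. We need the localized error term in \eqref{vir}, so we include the whole proof. We write $\p_t^+$ for the upper right Dini derivative.

\begin{lem}\label{vir1}
Let $0<\eta\le1$ and $N\ge3$. There is a functional $\cV$ on $\{\fy\in H^1:M(\fy)=m\}$ with
\begin{equation}\label{Vbd}
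 |\cV(\fy)|\lesssim\frac N\eta\|\im(\bar\fy\na\fy)\|_1
\end{equation}
and the following property. For each solution $U$ of \eqref{nlsl} of mass $m$, the function $\cV(U(t))$ is continuous, and
\begin{equation}\label{vir}
\begin{split}
 \p_t^+\cV(U)\le{}&4\|\na U\|_2^2-3\|U\|_4^4+C\frac{N\la}\eta\|\na U\|_2^2\\
 &+C\Bigl(\eta+\frac1{\log N}\Bigr)\|\na U\|_2\|\na U\|_{L^2(\Omega_\eta(U))}.
\end{split}
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: one level.} Let $F(s)=\int_{-\infty}^s\rho$. For $\vartheta>0$ put $\Psi(s)=\vartheta s^2/2-\int_0^sF$. Let $\Psi^c$ be the convex envelope of $\Psi$, and put $w=\Psi-\Psi^c\ge0$.

We have $w(s)=0$ exactly when the tangent to $\Psi$ at $s$ lies below $\Psi$. By Taylor's formula and \eqref{max}, this means $\rho^*(s)\le\vartheta$. So $w$ has compact support. On $\{w=0\}$ the envelope is differentiable with $(\Psi^c)'=\Psi'$. On each component of $\{w>0\}$ it is affine. Since $\Psi''\le\vartheta$, it follows that $(\Psi^c)'$ is Lipschitz. Put
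\[
 P_\vartheta=F+w'=\vartheta s-(\Psi^c)' .
\]
Then
\[
 P_\vartheta'=\vartheta\mathbf 1_{\{\rho^*>\vartheta\}}+\rho\mathbf 1_{\{\rho^*\le\vartheta\}}\in[0,\vartheta]\quad\text{a.e.},\qquad 0\le P_\vartheta\le m .
\]
Let $\tilde F,\tilde w,\tilde P_\vartheta$ come from a second function, with $F-\tilde F\in L^2$. Then
\[
 -\int(w-\tilde w)'(P_\vartheta-\tilde P_\vartheta)=\int w(\vartheta-\tilde P_\vartheta')+\int\tilde w(\vartheta-P_\vartheta')\ge0 .
\]
Equivalently,
\begin{equation}\label{mono}
 \|P_\vartheta-\tilde P_\vartheta\|_{L^2}^2\le\int(F-\tilde F)(P_\vartheta-\tilde P_\vartheta).
\end{equation}

\emph{Step 2: the derivative of $\rho^*$.} Let $\cM$ be the uncentered Hardy--Littlewood maximal operator on $\R$. For each fixed $r$, the first average in \eqref{max} has $s$-derivative bounded by $2\cM\rho'\in L^2$. Hence $\rho^*$ is locally absolutely continuous, with $(\rho^*)'\in L^2$.

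Suppose that $\rho^*$ is differentiable at $s$ and $\rho^*(s)>\rho(s)$. Then the second supremum in \eqref{max} is attained at some $s_1\neq s$. With $s_1$ fixed, that average touches $\rho^*$ from below at $s$. Differentiating it gives
\[
 (\rho^*)'(s)=\frac{2(\rho^*(s)-\rho(s))}{s_1-s}.
\]
There is $z$ between $s$ and $s_1$ with $\rho(z)=\rho^*(s)$, and $\sqrt{\rho(z)}-\sqrt{\rho(s)}\le|s_1-s|\,\cM\beta(s)$. Thus
\begin{equation}\label{maxd}
 |(\rho^*)'|\le4\sqrt{\rho^*}\,\cM\beta\qquad\text{a.e. on }\{\rho^*>\rho\}.
\end{equation}

\emph{Step 3: averaging.} Let $d\pi=d\vartheta/(\vartheta\log N)$ on $[\eta/N,\eta]$, and put $f=\int\vartheta^{-1}P_\vartheta\,d\pi$. Then
\[
 0\le f\le mN/\eta,\qquad 0\le f'\le1,\qquad f'=1\text{ on }\{\rho^*>\eta\}.
\]
More precisely, $f'=A(\rho^*)+\rho B(\rho^*)$, where $A(r)=\pi\{\vartheta<r\}$ and $B(r)=\int_{\vartheta\ge r}\vartheta^{-1}d\pi$. Both functions are bounded and Lipschitz, and $B'(r)=-A'(r)/r$. Moreover $A'(r)$ and $B(r)$ lie between $0$ and $\mathbf 1_{\{r\le\eta\}}/(r\log N)$. Hence
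\[
 f''=A'(\rho^*)(1-\rho/\rho^*)(\rho^*)'+B(\rho^*)\rho'\in L^2 .
\]
By \eqref{maxd} and $|\rho'|\le2\sqrt{\rho^*}\beta$,
\begin{equation}\label{f2}
 |f''\rho'|\le\frac{8\cM\beta+4\beta}{\log N}\,\beta\,\mathbf 1_{\{\rho^*\le\eta\}} .
\end{equation}
Define $\cV(\fy)=\sum_k\int f_kj_k\,ds$. It satisfies \eqref{Vbd}.

\emph{Step 4: the time derivative.} Take $\fy=U(t)$ and fix $k$. By \eqref{cons}, $\p_tF=-j\in C_tL^2$. By \eqref{mono}, $\|f(t+\tau)-f(t)\|_{L^2}=O(\tau)$, so $\cV(U(t))$ is continuous. Also by \eqref{mono},
\[
 \int(f(t+\tau)-f(t))(F(t+\tau)-F(t))\ge0 .
\]
Since $F(t+\tau)-F(t)=-\tau j(t+\tau)+o(\tau)$ in $L^2$, it follows that
\[
 \int(f(t+\tau)-f(t))\,j(t+\tau)\le o(\tau)\qquad(\tau\downarrow0).
\]
So $\p_t^+\int fj$ is at most the derivative taken with $f=f(t)$ frozen. We test \eqref{cons} with this $f$. That is justified by cutoff and mollification, because $f$ and $f'$ are bounded and continuous and $f''\in L^2$. We obtain
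\[
 \p_t^+\int fj\le\int_{\R^3}f'(x_k)\bigl(4|\p_kU|^2-|U|^4\bigr)+\int_\R f''\rho'-2\int_{\R^3}f(x_k)\,\p_kV_\la|U|^2 .
\]

The first term is at most $4\|\p_kU\|_2^2-\|U\|_4^4+\int_{\{\rho^*(x_k)\le\eta\}}|U|^4$. The two-dimensional Gagliardo--Nirenberg inequality gives $\int|U|^4dx'\lesssim\rho\int|\na U|^2dx'$. So the last integral is $O(\eta\|\na U\|_{L^2(\Omega_\eta)}^2)$.

By \eqref{f2} and the $L^2$ maximal theorem, the second term is $O(\|\na U\|_2\|\na U\|_{L^2(\Omega_\eta)}/\log N)$. By \eqref{small} and Sobolev's inequality, the third is $O(N\eta^{-1}\la\|\na U\|_2^2)$. Summing over $k$ gives \eqref{vir}.
\end{proof}

\begin{lem}\label{vir2}
There are constants $N$ and $r_0>0$ with the following property. Let $0<r\le r_0$, take $\eta=\sqrt r$, and let $U$ be normalized with $\ga\le r$. Write $D(t)=D(U(t))$.
\begin{enumerate}
\item[(i)] If $D(t)\ge r$, then $\p_t^+\cV(U(t))\le-D(t)$.
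\item[(ii)] If $D\ge r$ on $[t_-,t_+]$ and $D(t_\pm)=r$, then $\int_{t_-}^{t_+}D\,dt\lesssim\sqrt r$.
\item[(iii)] If $D\ge r$ from some time to the end of the lifespan, then $U$ blows up in finite time.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We claim that, when $D\ge r$,
\begin{equation}\label{ext}
 \|\na U\|_2\|\na U\|_{L^2(\Omega_\eta(U))}\lesssim D,
\end{equation}
with a constant independent of $r$ and $N$. If $D\gtrsim1$, this follows from $\|\na U\|_2^2=3m+D$.

Otherwise, by \eqref{dD}, $U=g(Q+v)$ with $\|v\|\lesssim D\ll1$. The claim is invariant under $G$, so we may take $g$ to be the identity. Then $\int_{-1}^1\rho_k\ge c>0$ for each $k$. Given $s\in\R$, at least half of this mass lies on one side of $s$. In \eqref{max} choose $s_1=\pm(|s|+2)$ on that side. Then $|s_1-z|\ge|s|+1$ for $|z|\le1$, and $|s_1-s|\le2(|s|+1)$. Hence
\[
 \rho_k^*(s)\ge\frac c{4(|s|+1)} .
\]
So $\Omega_\eta(U)\subset\{|x|\ge c/(4\eta)-1\}$. By the decay of $\na Q$,
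\[
 \|\na U\|_{L^2(\Omega_\eta(U))}\lesssim\|v\|+\eta^2\lesssim D .
\]
This proves \eqref{ext}.

Next, $1+\|\na U\|_2^2\lesssim D/r$ and $\la\le\ga^2\le r^2$. So \eqref{K}, \eqref{vir} and \eqref{ext} give
\[
 \p_t^+\cV\le-2D+C\Bigl(\frac1{\log N}+N\sqrt r\Bigr)D .
\]
Choose $N$ large and then $r_0$ small.

(ii) At $t_\pm$ we have $d(U)\lesssim r$ by \eqref{dD}. Hence $\|\im(\bar U\na U)\|_1\lesssim r$, and $|\cV|\lesssim\sqrt r$ by \eqref{Vbd}. Now integrate (i).

(iii) Suppose that $D\ge r$ on $[t_1,\infty)$, and put $Z(t)=\int_{t_1}^tD$. By \eqref{Vbd}, $|\cV|\lesssim_r\sqrt D$. So (i) gives $Z\lesssim_r1+\sqrt{Z'}$, where the constant also depends on $U(t_1)$. Since $Z\to\infty$, we get $Z'\ge cZ^2$ for some $c>0$ and all large $t$. This is impossible on a half-line.
\end{proof}

Part (ii) is an integrated virial bound of the kind used at the threshold energy in \cite{DMe,DR}.

\section{Proof of the one-pass theorem}

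We use normalized solutions and rescaled time. Let $\si$ be so small that $|D|\le\si$ and $\ga\le\si$ imply $d\le\de_0$ and $\ga\le\de_0$. This is possible by \eqref{dD}.

\begin{proof}[Proof of Theorem \ref{onepass}(i)]
Let $r<\min(r_0,\si/2)$. Take $\de(\si)\le r$ so small that $|D(U(0))|<r$. Let $t_-$ be the last time before $t_1$ at which $D=r$.

Suppose that $D$ returns to the value $r$, for the first time at $t_+>t_1$. By \eqref{holder}, $D$ needs a time bounded below in terms of $\si$ to pass from $\si/2$ to $\si$. So $\int_{t_-}^{t_+}D\ge c(\si)>0$. For small $r$ this contradicts Lemma \ref{vir2}(ii). Hence $D>r$ after $t_-$, and Lemma \ref{vir2}(iii) gives blow-up.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onepass}(ii)]
We argue by compactness, as in \cite[Section 5.2]{N2}. If the claim fails, there are normalized solutions $U_n$ which do not relax, which reach $D\le-\si$ at a positive time, and which satisfy $\ga_n\to0$ and $d(U_n(0))\to0$.

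Let $t_n$ be the first positive time with $|D(U_n(t_n))|=\si$. By part (i), $D(U_n(t_n))=-\si$ for large $n$. By \eqref{dD} and \eqref{unit}, $t_n\to\infty$. Lemma \ref{hyp} then gives, for each fixed $k\ge0$,
\begin{equation}\label{back}
 \limsup_{n\to\infty}d(U_n(t_n-k))\lesssim e^{-\al k/2}.
\end{equation}

Let $g_nQ$ be a point of $\cQ$ closest to $U_n(t_n)$, and put $W_n(t)=g_n^{-1}U_n(t_n+t)$. Then $W_n$ solves \eqref{nlsl} with a translate of $V_{\la_n}$, and these potentials tend to $0$ in $\dot W^{1,3/2}$. On $[-t_n,0]$, $W_n$ is uniformly bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$. Along a subsequence, $W_n(t)\rightharpoonup W(t)$ in $H^1$ for every $t\le0$. By local compactness, $W$ solves the equation with $V=0$. By uniqueness in $L^\infty_tH^1$ \cite[Section 4.2]{Ca}, it is the strong solution with data $W(0)$.

By \eqref{hn}, the closest point of $\cQ$ moves by $O(1)$ in $G$ per unit time. So for fixed $k$ the closest points to $W_n(-k)$ stay in a compact set, and \eqref{back} yields
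\begin{equation}\label{Wlim}
 \dist_{H^1}(W(-k),\cQ)\lesssim e^{-\al k/2}.
\end{equation}
By conservation, $M(W)=m$ and $E_0(W)=m/2$. Equality of the masses gives $W_n(0)\to W(0)$ in $L^2$, and hence in $L^4$. By \eqref{E0}, $\limsup E_0(W_n(0))\le E_0(W)$. So the convergence is strong in $H^1$, and $D(W(0))=-\si$.

By (F3), $W$ is global and scatters in at least one direction. By \eqref{Wlim}, it does not scatter backward, so it scatters forward. Hence there is $T>0$ with
\[
 \sup_{t\ge0}\|e^{it\Delta}W(T)\|_4<\nu/16 .
\]
By continuous dependence on the data and the potential, $W_n(T)\to W(T)$ in $H^1$. So the same bound holds for $U_n(t_n+T)$ when $n$ is large. By Lemma \ref{lin}, the solution $U_n(t_n+T+\cdot)$ satisfies the hypotheses of Lemma \ref{crit}(i) with $t_0=0$. It therefore relaxes, a contradiction.
\end{proof}

\section{Invariant cones}

We use Hadamard's cone method in discrete time; compare \cite{BJ} and \cite[Section 7]{N2}.

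For $w\in H^1$ write $w=b_+(w)Y_++b_-(w)Y_-+\zeta$. Let $\Pi$ be the $H^1$-orthogonal projection onto $\cN$. For a small constant $c_0>0$ put
\[
 q(w)^2=b_-(w)^2+\ip{L\zeta}\zeta+c_0^2\|\Pi\zeta\|^2 .
\]
By \eqref{coer} with $\xi=Y_++Y_-$, we have $\ip{L\zeta}\zeta\gtrsim\|\zeta-\Pi\zeta\|^2$. Since $e^{\cA}$ fixes $\cN$ pointwise, it follows that $\|\Pi e^{\cA}\zeta\|\le\|\Pi\zeta\|+C\ip{L\zeta}\zeta^{1/2}$. So we can fix $c_0$ such that the seminorm $q$ satisfies
\begin{equation}\label{q}
 q(e^{\cA}w)\le e^{\al/4}q(w),\qquad q(w)\simeq\|w-b_+(w)Y_+\| .
\end{equation}

The difference $q(w)^2-\|w\|^2$ consists of $-\int Q^2(3(\re w)^2+(\im w)^2)$ and finitely many products of linear functionals with Schwartz kernels. The norm $\|w\|$ is $G$-invariant. Moving $h\in G$ onto the coefficients therefore gives, for $|h|\le1$,
\begin{equation}\label{qh}
 |b_+(hw)-b_+(w)|+|q(hw)-q(w)|\lesssim|h|^{1/2}\|w\| .
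\end{equation}

Let $\de_1>0$ be small and $0\le\la\le\de_1^2$. Let $U$ be a forward global solution of \eqref{nlsl}, not necessarily normalized. A \emph{frame} for $U$ is a sequence $(g_n)_{n\ge0}$ in $G$ with $\|g_n^{-1}U(n)-Q\|<\de_1^2$ for all $n$. Given a frame and a second solution $U'$ of the same equation, put
\[
 w_n=g_n^{-1}(U'(n)-U(n)),\qquad p_n=b_+(w_n),\qquad q_n=q(w_n).
\]
Suppose that $\|w_n\|\le\de_1$. Then $U'$ exists up to time $n+1$. By \eqref{tay2} and \eqref{hn},
\[
 w_{n+1}=h_ne^{\cA}w_n+O(\de_1\|w_n\|),\qquad|h_n|\lesssim\de_1^2 .
\]
With \eqref{q} and \eqref{qh} this gives
\begin{equation}\label{rec}
 |p_{n+1}-e^\al p_n|\le C\de_1(|p_n|+q_n),\qquad q_{n+1}\le e^{\al/4}q_n+C\de_1(|p_n|+q_n).
\end{equation}

\begin{lem}\label{cone}
There is $\ka\in(0,1)$ such that, for each sufficiently small $\de_1$, there is $\si_0>0$ with the following property. Suppose that $0<\|w_n\|\le\de_1$.
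\begin{enumerate}
\item[(i)] If $q_n\le\ka|p_n|$, then $q_{n+1}\le\ka|p_{n+1}|$ and $p_{n+1}/p_n\ge e^{2\al/3}$. Moreover, for some $k>n$,
\[
 \operatorname{sign}(p_n)\,D(U'(k))>\si_0 .
\]
\item[(ii)] If $q_n\ge\ka|p_n|$, then $q_{n+1}\le e^{\al/3}q_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The one-step assertions follow from \eqref{rec} when $\de_1\ll\ka$. In case (i), iterate up to the first $k>n$ with $\|w_k\|>\de_1$. Then $|p_k|\simeq\|w_k\|\simeq\de_1$, $q_k\le\ka|p_k|$, and $p_k$ has the sign of $p_n$. The functional $D$ is $G$-invariant, and
\[
 D(Q+v)=2\ip{Q^3}v+4\ip Qv+O(\|v\|^2).
\]
Since $\ip Q{Y_+}=0$, we get
\[
 D(U'(k))=2\ip{Q^3}{Y_+}p_k+O(\ka|p_k|+\de_1^2).
\]
By \eqref{sign}, the claim holds with $\ka$ small and $\si_0$ a small multiple of $\de_1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We fix the constants in this order.
\begin{enumerate}
\item Take $\ka$, $\de_1\ll\ka$ and $\si_0$ as in Lemma \ref{cone}. Decrease $\si_0$ so that it meets the smallness condition at the start of Section 5.
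\item Take $\de\le\de(\si_0)$ with $\de\ll\min(\de_1^2,\si_0,r_0)$.
\item Take $\e_0\ll\de$ so small that the lemmas of Section 3 apply, with $\si$ in Lemma \ref{mor} a fixed small multiple of $\de$.
\end{enumerate}
Part (b) and the openness of $\cS$ were proved in Section 3. The three sets are disjoint, because on $\cT$ the normalized solution has $\|U(t)\|_4\gtrsim1$ for large $t$.

\subsection*{Parts (a) and (c)}
Let $\cO=\{\fy\in\cH_\e:d(\fy)<\de\}$, and let $u_0\in\cO$. By Theorem \ref{onepass}, $u_0\in\cB$ if $D(u(t))\ge\si_0$ at some positive time, and $u_0\in\cS$ if $D(u(t))\le-\si_0$ at some positive time. In the remaining case the solution is forward global. Lemma \ref{hyp}, with $t_2\to\infty$, then gives
\begin{equation}\label{trap}
 |D(U(t))|<\si_0,\qquad d(U(t))\lesssim e^{-\al t/2}\de+\ga(u_0)\qquad(t\ge0).
\end{equation}
Since $\e_0\ll\de$, this means $u_0\in\cT$. Thus $\cO\subset\cS\cup\cB\cup\cT$, and \eqref{trap} holds on all of $\cT\cap\cO$. Also, $\cB\cap\cO$ is open, because it is the set of data in $\cO$ for which $D(u(t))>\si_0$ at some $t>0$.

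The three sets are invariant under the flow. So it remains to consider a forward orbit in $\cH_\e$ that never meets $\cO$. On such an orbit $d\ge\de$. By \eqref{dD}, $|D|\ge c\de$ along the orbit, and $D$ has constant sign. If $D>0$, Lemma \ref{vir2}(iii) gives blow-up. If $D<0$, Lemma \ref{mor} gives relaxation. This proves (a).

An orbit in $\cT$ meets $\cO$, so \eqref{trap} gives the first claim in (c). An orbit in $\cT\cap\overline\cT$ meets $\cO$ at arbitrarily negative times. Applying \eqref{trap} from those times gives the second claim. In particular $\cT\cap\overline\cT\subset\cO$.

\subsection*{Part (d)}
The flow over a fixed time is a local diffeomorphism which preserves $\cS$, $\cB$ and $\cT$. So it suffices to work near a point $\fy^0\in\cT\cap\cO$. We rescale all nearby data with the same parameter $\la=\la(\fy^0)$, and keep the names of the sets. By \eqref{trap}, each solution with data in $\cT$ near $\fy^0$ satisfies
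\[
 \dist_{H^1}(U(t),\cQ)\lesssim\de+|M(U)-m|\qquad(t\ge0).
\]
So it has a frame. We may use the same first element $g_0$ for all these frames.

\emph{The graph.} For small $r>0$, let $U_{a,\psi}$ be the solution with data
\[
 \fy^0+g_0(aY_++\psi)\in\cO,\qquad|a|\le r,\quad\psi\in\ker b_+,\quad q(\psi)<\ka r .
\]
Compare it with $U_{0,0}$. Lemma \ref{cone}(i) and Theorem \ref{onepass} show that the data lie in $\cB$ for $a=r$ and in $\cS$ for $a=-r$. Both sets are open in $\cO$. So for each $\psi$, some value $a=\Theta(\psi)\in(-r,r)$ gives data in $\cT$.

Now compare $U_{a,\psi}$ with $U_{\Theta(\psi),\psi}$ in the same way. The data lie in $\cB$ for $a>\Theta(\psi)$ and in $\cS$ for $a<\Theta(\psi)$. So $\cT$ is locally the graph of $\Theta$. By \eqref{trap}, the difference of two trapped solutions cannot satisfy the hypothesis of Lemma \ref{cone}(i). Hence
\[
 |\Theta(\psi')-\Theta(\psi)|\le\ka^{-1}q(\psi'-\psi).
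\]
This proves the local separation.

\emph{Regularity.} Fix $\psi^1$, a frame $(g_k)$ for $U_{\Theta(\psi^1),\psi^1}$ beginning with $g_0$, and $n\ge1$. Let $\psi,\psi'$ be close to $\psi^1$, and put $U=U_{\Theta(\psi),\psi}$ and $U'=U_{\Theta(\psi'),\psi'}$. By continuity, $g_0,\dots,g_n$ extend to a frame for $U$, and $\|w_k\|\le\de_1$ for $k\le n$. Since $U'$ is trapped, Lemma \ref{cone} gives $q_k\ge\ka|p_k|$, and therefore
\begin{equation}\label{slow}
 |p_k|+q_k\lesssim\ka^{-1}e^{\al k/3}\|\psi'-\psi\|\qquad(0\le k\le n).
\end{equation}

The function $(a,\psi)\mapsto b_+(g_n^{-1}U_{a,\psi}(n))$ is $C^1$ near $(\Theta(\psi^1),\psi^1)$. Let $A_n$ and $\ell_n$ be its partial derivatives in $a$ and $\psi$ at that point. Lemma \ref{cone}(i), applied to small changes of $a$, gives $A_n\ge e^{2\al n/3}$. Since $\Theta$ is Lipschitz,
\[
 p_n=A_n(\Theta(\psi')-\Theta(\psi))+\ell_n(\psi'-\psi)+o(\|\psi'-\psi\|)
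\]
as $\psi,\psi'\to\psi^1$. With \eqref{slow} this yields
\[
 \limsup_{\psi,\psi'\to\psi^1}\frac{|\Theta(\psi')-\Theta(\psi)+A_n^{-1}\ell_n(\psi'-\psi)|}{\|\psi'-\psi\|}\lesssim\ka^{-1}e^{-\al n/3}.
\]
So the functionals $-A_n^{-1}\ell_n$ form a Cauchy sequence in norm, and their limit is a strict derivative of $\Theta$ at $\psi^1$. A function that is strictly differentiable at every point of an open set is $C^1$.

\emph{Transversality.} Iterating the first inequality in \eqref{rec} gives
\[
 |p_0|\le e^{-\al n}|p_n|+C\de_1\sum_{k<n}e^{-\al k}(|p_k|+q_k).
\]
Insert \eqref{slow}, let $\psi,\psi'\to\psi^1$, and then let $n\to\infty$. We get $\|\Theta'\|\lesssim\de_1/\ka$. So the tangent space of $\cT$ at $\fy^0$ is the kernel of a functional of the form $(b_++O(\de_1/\ka))\circ g_0^{-1}$.

If $\fy^0\in\cT\cap\overline\cT$, apply this to $\overline{\fy^0}$ and conjugate. The tangent space of $\overline\cT$ at $\fy^0$ is then the kernel of $(b_-+O(\de_1/\ka))\circ g_0^{-1}$. The two functionals are linearly independent because $\de_1\ll\ka$. This proves (d).

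\subsection*{Part (e)}
Consider the real functions
\[
 \fy_a=c_a\bigl(Q+a(Y_++Y_-)\bigr),\qquad|a|\le r,
\]
where $c_a>0$ is chosen so that $M(\fy_a)=m$. Then $c_a=1+O(a^2)$ and $E_0(\fy_a)=m/2+O(a^2)$.

First take $\la=0$. Compare the solution with data $\fy_a$ with $e^{it}Q$, in the frame $g_n=e^{in}$. By \eqref{tay1},
\[
 w_n=ae^{\al n}Y_++ae^{-\al n}Y_-+O_n(a^2).
\]
Fix $n$ large, and then $r\ll\e$ small. Lemma \ref{cone}(i) shows that the solution with data $\fy_{\pm r}$ reaches $\pm D>\si_0$ at some positive time. By continuous dependence on the potential, the same holds for \eqref{nlsl} with any sufficiently small $\la>0$.

For such $\la$, the curve $a\mapsto\la^{-1}\fy_a(\cdot/\la)$ lies in $\cO$. By Theorem \ref{onepass} it joins $\cS$ to $\cB$, so it meets $\cT$. The curve consists of real functions, so the meeting point lies in $\cT\cap\overline\cT$. Thus $\cT\cap\overline\cT$ contains data of every sufficiently small mass.

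By the transversality and local separation in (d), every neighborhood of such a point meets all nine sets. So each of the nine sets contains data of infinitely many different masses, and hence infinitely many orbits. This completes the proof of Theorem \ref{main}. \qed

\end{document}
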